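\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\hcodim}{hcodim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Kod}{\mathsf{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}

\begin{document}
\title{Hodge structures coming from non-K\"ahler geometry}
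\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck asked for intrinsic conditions satisfied by the Hodge structures of algebraic varieties, and Kreutz asked for conditions which are also sufficient. We study these questions for compact complex manifolds. We show that a $\Q$-Hodge structure is, up to a Tate twist, a direct summand of the cohomology of a complex nilmanifold if and only if its Hodge filtration satisfies Griffiths transversality for all derivations of the field $\C$. Every such Hodge structure is, up to a Tate twist, a full cohomology group of a compact complex manifold. This includes all Hodge structures whose Hodge filtration is defined over $\Qbar$. The construction works in families and realizes the canonical variations of Hodge structure on all Shimura varieties, including those of type $E_6$ and $E_7$. We also obtain cohomology groups of compact complex manifolds which are polarizable Hodge structures and provably do not come from algebraic geometry.
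\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a compact complex manifold. Its cohomology $\HH^m(X,\Q)\otimes_\Q\C$ carries a \emph{Hodge filtration}: $F^p$ consists of the classes of closed forms all of whose components have holomorphic degree at least $p$. If $F^p\oplus\overline{F^{m+1-p}}$ is the whole space for every $p$, then $\HH^m(X,\Q)$ is a pure Hodge structure of weight $m$. This happens in every degree when $X$ is K\"ahler, but it can happen in a given degree without any K\"ahler hypothesis.

\subsection{Realizing Hodge structures}

We say that a Hodge structure \emph{comes from algebraic geometry} if it embeds in a finite sum of Tate twists of cohomology groups of smooth projective varieties. In \cite[p.~300]{Gro}, Grothendieck asked for an intrinsic property of such Hodge structures beyond polarizability. Kreutz \cite{Kre} proposed one, the inequality $\trdeg H\ge\hcodim H$ (see Remark \ref{rmkKreutz}), and deduced it from Andr\'e's generalized period conjecture and the conjecture that Hodge classes are motivated. It predicts that a Hodge structure whose filtration is defined over $\Qbar$ can come from algebraic geometry only if it is of Shimura type. A general theorem on algebraic relations among periods has very recently been announced \cite{OAI}; we make no use of it.

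Kreutz also raised the problem of finding \emph{sufficient} conditions. This requires a way to build a manifold out of a Hodge structure. The classical way is Riemann's construction of abelian varieties, which gives the Hodge structures of abelian motives. Deligne \cite{DelSh} expressed the hope that all Shimura varieties with rational weight are moduli spaces of motives. This is known in the case of abelian type (see \cite{Mil}), and is open for the types $E_6$ and $E_7$.

In this paper we drop the requirement that the manifold be algebraic.

\begin{ques}\label{question}
Which Hodge structures, and which variations of Hodge structure, come from compact complex manifolds?
\end{ques}

Griffiths transversality does not depend on the K\"ahler condition, so it remains a constraint here. Nor do the intermediate Jacobians of \cite{Gri} answer the question, since a complex torus remembers only one step of the Hodge filtration.

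\subsection{A transversality condition}

A derivation $\partial$ of the field $\C$ acts on $H_\C=H\otimes_\Q\C$ through the second factor. This allows one to impose Griffiths transversality on a single Hodge structure.

\begin{defn}\label{deftrans}
A $\Q$-Hodge structure $H$ is \emph{transversal} if $\partial(F^p)\subseteq F^{p-1}$ for all $p$ and all derivations $\partial$ of $\C$.
\end{defn}

\begin{ex}
\begin{enumerate}[(i)]
\item If the Hodge filtration is defined over $\Qbar$, then $H$ is transversal, because derivations vanish on $\Qbar$.
\item All Hodge structures of Shimura type are transversal (Lemma \ref{lemShimura}).
\end{enumerate}
\end{ex}

Our first result says that this condition is sufficient for a realization, and that for complex nilmanifolds it is also necessary.

\begin{thm}\label{thmA}
Let $H$ be a pure $\Q$-Hodge structure of weight $w$.
\begin{enumerate}[(i)]
\item $H$ is transversal if and only if some Tate twist of $H$ is a direct summand, compatibly with the Hodge filtration, of a rational cohomology group of a complex nilmanifold.
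\item If $H$ is transversal, there are a compact complex manifold $X$, an integer $n$ and an isomorphism of Hodge structures
$$\HH^{w+2n}(X,\Q)\cong H(-n).$$
\end{enumerate}
\end{thm}

In particular, the Hodge structures over $\Qbar$ which Kreutz excludes from algebraic geometry are all, up to a twist, cohomology groups of compact complex manifolds.

The second result provides the families predicted by Deligne, with complex manifolds in place of motives. Let $\DD$ be a connected component of a Shimura datum for a reductive group $G$. Let $\Gamma\subset G(\Q)\cap G(\R)^+$ be an arithmetic subgroup acting freely on $\DD$, and put $S=\Gamma\backslash\DD$.

\begin{thm}\label{thmB}
Let $\mathbb V$ be the variation of Hodge structure on $S$ attached to a rational representation of $G$ which is pure of weight $w$. There are a proper holomorphic submersion $f:\mathcal X\to S$, an integer $n$ and an isomorphism of variations of Hodge structure
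$$R^{w+2n}f_*\Q\cong\mathbb V(-n).$$
Moreover, a Tate twist of $\mathbb V$ is a direct summand of the cohomology of a holomorphic family of complex nilmanifolds over $S$.
\end{thm}

There is no restriction on the type of $G$. Finally, one does not need any conjecture to see that the construction leaves algebraic geometry.

\begin{thm}\label{thmC}
There are a compact complex manifold $X$ and an integer $m$ such that $\HH^m(X,\Q)$ is a polarizable Hodge structure of weight $m$ and rank four which does not come from algebraic geometry.
\end{thm}

These theorems do not settle the algebraic questions of Kreutz and Deligne. Our manifolds are not K\"ahler, and we make no claim about the purity of their cohomology in other degrees. Also, we characterize only the Hodge structures coming from nilmanifolds. For arbitrary compact complex manifolds transversality is not necessary (Remark \ref{rmkKreutz}).

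\subsection{Idea of proof}

The realization of a transversal Hodge structure $H$ has three steps.
\begin{enumerate}[(i)]
\item We expand the periods of $H$ in Taylor series. Transversality says that certain coefficients vanish, and this exhibits $H$ as a quotient of a sum of twisted tensor powers of a weight one Hodge structure (Proposition \ref{propquotient}). The quotient map is rational and induces the filtration of $H$. It does not preserve weights, and so it has no counterpart in K\"ahler geometry.
\item The differential of a nilmanifold multiplies only by classes of degree one. We write an arbitrary quotient of a tensor power as a telescope of such multiplications, inserting one tensor factor at a time. The classes of degree one in Kodaira surfaces serve as placeholders for the missing factors (Proposition \ref{propmodel}).
\item We remove the remaining cohomology in the relevant degree, using the units of a totally real field and a finite group action on Calabi--Eckmann manifolds (Proposition \ref{propisolate}).
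\end{enumerate}
The last two steps are functorial, and the first can be made equivariant. This gives Theorem \ref{thmB}.

\subsection{Relation with other work}

Several ingredients have classical precedents. For variations of Hodge--Tate structures, Goncharov \cite{Gon} expresses transversality through the map $\mathcal O\otimes_\Q\mathcal O\to\Omega^1$, which is close in spirit to step (i). Long zigzags in the forms of a nilmanifold were used by Bigalke and Rollenske \cite{BR} to produce differentials in the Fr\"olicher spectral sequence. Step (iii) borrows the use of units from \cite{OT} and the use of free finite quotients from the construction of Godeaux and Serre. The monodromy argument for Theorem \ref{thmC} is a simple instance of that of Friedman and Laza \cite{FL}.

Simpson \cite{Sim} conjectures that the local system underlying any polarizable integral variation of Hodge structure on an algebraic variety is of geometric origin. Theorem \ref{thmB} suggests asking whether every such variation with one transversal fiber comes, together with its Hodge filtration, from a family of compact complex manifolds. We do not know this.

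\section{Filtered spaces and nilmanifolds}

\subsection{Transversal filtrations}

A \emph{filtered space} is a finite dimensional $\Q$-vector space $H$ with a finite decreasing filtration $F^\bullet$ of $H_\C$. Morphisms are $\Q$-linear maps preserving $F^\bullet$. For pure Hodge structures of the same weight, these are the morphisms of Hodge structures. Sums, tensor products, duals, rational subspaces and rational quotients receive the usual induced filtrations, and $F^p(H(-n))=F^{p-n}H$. A $\Q$-vector space without further structure is given the \emph{trivial} filtration, with $F^0$ the whole space and $F^1=0$.

A morphism $\phi$ is a \emph{quotient map} if $\phi(F^p)=F^p$ for all $p$, and an \emph{embedding} if $\phi^{-1}(F^p)=F^p$ for all $p$. Duality exchanges the two notions. The cohomology of a filtered complex is filtered by the images of the cocycles in $F^p$.

\begin{lem}\label{lemKunneth}
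The K\"unneth isomorphisms for bounded filtered complexes and for compact complex manifolds are isomorphisms of filtered spaces.
\end{lem}
\begin{proof}
Over $\C$, an embedding of finitely filtered vector spaces has a filtered retraction and a quotient map has a filtered section. Hence a filtered complex is the filtered direct sum of its cohomology and an acyclic complex. This gives the first claim. For manifolds, the exterior product of forms is a quasi-isomorphism on each $F^p$, by the K\"unneth formula for Dolbeault cohomology.
\end{proof}

Definition \ref{deftrans} makes sense for any filtered space.

\begin{lem}\label{lemstable}
Transversality is preserved by twists, sums, tensor products, duals, rational subspaces and rational quotients. It holds if $F^0=H_\C$ and $F^2=0$.
\end{lem}
\begin{proof}
This follows from the Leibniz rule and the fact that derivations preserve the complexification of every rational subspace.
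\end{proof}

Applying $1+\varepsilon\partial:\C\to\C[\varepsilon]/(\varepsilon^2)$ to the flag $F^\bullet$ gives a tangent vector to the flag variety of $H$, namely the collection of linear maps $\partial:F^p\to H_\C/F^p$. As $\partial$ varies, these vectors fill out the tangent space at $F^\bullet$ of the $\Qbar$-Zariski closure of $F^\bullet$. So $H$ is transversal if and only if this closure is horizontal at $F^\bullet$.

Recall that a Hodge structure is \emph{of Shimura type} if $F^{-1}\mathfrak g=\mathfrak g_\C$ for the Lie algebra $\mathfrak g$ of its Mumford--Tate group. The fibers of the variation $\mathbb V$ in Theorem \ref{thmB} have this property.

\begin{lem}\label{lemShimura}
A Hodge structure of Shimura type is transversal.
\end{lem}
\begin{proof}
The orbit $\mathcal F$ of $F^\bullet$ under the complex Mumford--Tate group is defined over $\Qbar$, because the conjugacy class of the Hodge cocharacter is. Hence it contains the $\Qbar$-Zariski closure of $F^\bullet$. Its tangent space $\mathfrak g_\C/F^0\mathfrak g=F^{-1}\mathfrak g/F^0\mathfrak g$ is horizontal.
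\end{proof}

\begin{rmk}\label{rmkKreutz}
In the notation of \cite{Kre}, $\trdeg H$ is the dimension of the $\Qbar$-Zariski closure of $F^\bullet$, and $\hcodim H=\dim\mathfrak g_\C/F^{-1}\mathfrak g$. A transversal Hodge structure therefore satisfies
$$\trdeg H\le\dim\mathcal F-\hcodim H.$$
Thus nilmanifolds impose an upper bound on the transcendence degree, where algebraic varieties should impose a lower bound. The middle cohomology of a very general quintic threefold has $\trdeg H=\dim\mathcal F$, since its monodromy is Zariski dense in the symplectic group, and so it is not transversal.
\end{rmk}

\subsection{Complex nilmanifolds}

By a \emph{weight one structure} we mean a $\Q$-Hodge structure of type $\{(1,0),(0,1)\}$, not necessarily polarizable. Let $E$ be the one with basis $x,y$ and $F^1=\C(x+iy)$. We write $E'$ and $E''$ for copies of $E$ with bases $x',y'$ and $x'',y''$.

\begin{defn}
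A \emph{model} is a weight one structure $V$ with a morphism of filtered spaces $d:V\to\Wedge^2V$ which is dual to a nilpotent Lie bracket on $\mathfrak n=V^*$. We write $\HH^j(V)$ for the cohomology of the filtered complex $(\Wedge V,d)$.
\end{defn}

The Hodge structure on $V$ defines a left invariant almost complex structure on the simply connected group $\exp\mathfrak n_\R$. The condition $d(F^1V)\subseteq F^1\Wedge^2V$ says that it is integrable. If $\Lambda\subset\mathfrak n$ is a lattice, then $\exp\Lambda$ generates a discrete cocompact subgroup \cite[Theorem 2.12]{Rag}. The quotient $X$ of $\exp\mathfrak n_\R$ by a discrete cocompact subgroup of $\exp\mathfrak n$ is a \emph{complex nilmanifold} with model $V$. All complex nilmanifolds are of this form.

\begin{lem}[cf. \cite{Nom, Bel}]\label{lemNomizu}
The inclusion of invariant forms induces an isomorphism of filtered spaces $\HH^j(V)\cong\HH^j(X,\Q)$.
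\end{lem}
\begin{proof}
It induces an isomorphism by Nomizu's theorem \cite{Nom}, compatible with the rational structures \cite{Sul}. It is clearly filtered. Integrating the coefficients of a form in an invariant frame against the Haar probability measure gives a retraction onto invariant forms. This retraction preserves types, and it commutes with $d$ because invariant vector fields preserve the measure. So the inverse is filtered as well.
\end{proof}

A \emph{grading} of a model by an abelian group $\Theta$ is a decomposition $V=\bigoplus_{\nu\in\Theta}V_\nu$ into Hodge substructures for which $d$ is homogeneous. We call $\nu$ the \emph{grade}, to distinguish it from the cohomological degree. The complex $\Wedge V$ and its cohomology are then filtered direct sums of their components $(\Wedge V)_\nu$ and $\HH^j(V)_\nu$.

\begin{ex}\label{exKodaira}
The model of a Kodaira surface is $\Kod=E\oplus E'$, with $dy=x'\wedge y'$ and with $x,x',y'$ closed. Give $E'$ grade $1$ and $E$ grade $2$. Then
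$$(\Wedge\Kod)_2=[\,E\to\Wedge^2E'\,],\qquad(\Wedge\Kod)_4=[\,\Wedge^2E\to E\otimes\Wedge^2E'\,].$$
Over $\C$, the first complex is the filtered direct sum of the trivially filtered line $\C x$ and the complex $[\C(x+iy)\to\C\,x'\wedge y']$, whose differential is a filtered isomorphism. So the inclusion of $\Q x$, placed in degree $1$, is a filtered homotopy equivalence over $\C$. The cohomology of the second complex is $(E/\Q x)\otimes\Wedge^2E'\cong\Q(-2)$, in degree $3$.
\end{ex}

\section{Linear algebra of transversal filtrations}

\subsection{Transversal filtrations and weight one structures}

\begin{prop}\label{propquotient}
Let $W$ be a weight one structure having $E$ as a direct summand, and let $K\subset\C$ be the field of definition of $F^1W$. Put $N=W\oplus\Q$. Let $H$ be a transversal filtered space whose filtration is defined over $K$. Then there are integers $k\ge1$ and $n$, a trivially filtered space $U$, and a quotient map
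$$\phi:N^{\otimes k}\otimes U\longrightarrow H(-n).$$
\end{prop}
\begin{proof}
Let $g=\dim F^1W$. Let $\mathrm{Gr}$ be the Grassmannian of $g$-planes in $W$, a variety over $\Q$, and let $z\in\mathrm{Gr}(\C)$ be the point $F^1W$. Filter $S_m=\HH^0(\mathrm{Gr},\mathcal O(m))$ by the order of vanishing at $z$.

As a representation of $\mathrm{GL}(W)$, the space $S_m$ is a direct summand of $(W^*)^{\otimes gm}$. We claim that it is a filtered direct summand of $(W^*(-1))^{\otimes gm}$. Choose a basis of $W_\C$ whose first $g$ vectors span $F^1W$. Sections of $\mathcal O(m)$ are then polynomials in the entries of a $g\times2g$ matrix $(A\,|\,B)$. The filtration on the tensor power comes from a cocharacter of $\mathrm{GL}(W_\C)$, which grades $S_m$ by the degree in $B$. Setting $A=1$ gives the expansion of a section at $z$, and the claim follows.

We show next that for large $m$ there is an embedding
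\begin{equation}\label{eqembedding}
H\longrightarrow\bigoplus_\alpha S_m(-p_\alpha).
\end{equation}
Choose a basis $(\xi_\alpha)$ of $H^*\otimes K$ and integers $p_\alpha$ such that $F^pH=\bigcap_{p_\alpha<p}\ker\xi_\alpha$. Fix an integer $e$ larger than all differences $p_\alpha-p_\beta$. Let $\operatorname{Spec}R$ be a standard affine chart of $\mathrm{Gr}$ containing $z$. Let $\mathfrak m\subset R_\C$ be the ideal of $z$ and $\mathfrak p=\mathfrak m\cap R$. The Artinian local $\Q$-algebra $R_{\mathfrak p}/\mathfrak p^eR_{\mathfrak p}$ has residue field $K$, so it has a coefficient field. We obtain ring homomorphisms
$$\sigma:K\longrightarrow R_{\mathfrak p}/\mathfrak p^eR_{\mathfrak p}\longrightarrow R_\C/\mathfrak m^e$$
lifting the inclusion $K\subset\C$.

Let $t_1,\dots,t_s$ be a transcendence basis of $K$, and extend the derivations $\partial/\partial t_j$ of $K$ to $\C$. In multi-index notation,
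\begin{equation}\label{eqTaylor}
\sigma(f)=\sum_\beta\frac{\partial^\beta f}{\beta!}\,(\sigma(t)-t)^\beta\quad\text{in }R_\C/\mathfrak m^e,\qquad f\in K.
\end{equation}
Indeed, both sides are ring homomorphisms lifting the inclusion of $K$. They agree on $\Q(t_1,\dots,t_s)$, over which $K$ is separable algebraic.

Since $H^*$ is transversal, $\partial^\beta\xi_\alpha$ vanishes on $F^pH$ when $|\beta|<p-p_\alpha$. As $\sigma(t_j)-t_j\in\mathfrak m$, formula \eqref{eqTaylor} shows that $\sigma(\xi_\alpha)$ maps $F^pH$ into $\mathfrak m^{p-p_\alpha}/\mathfrak m^e$ whenever $p\ge p_\alpha$ and $F^pH\ne0$. Lift $\sigma(\xi_\alpha)$ to $H^*\otimes R_{\mathfrak p}$ and clear denominators. This gives a $\Q$-linear map $\Xi_\alpha:H\to R$ with
$$\Xi_\alpha(F^pH)\subseteq\mathfrak m^{p-p_\alpha}\quad(p\ge p_\alpha),\qquad\Xi_\alpha(v)(z)=c_\alpha\,\xi_\alpha(v),$$
where $c_\alpha\in K^\times$. The ring $R$ is the increasing union of the spaces $S_m$, restricted to the chart. So for large $m$ the $\Xi_\alpha$ define a morphism \eqref{eqembedding}. If the image of $v\in H_\C$ lies in $F^p$, then $\xi_\alpha(v)=0$ for all $\alpha$ with $p_\alpha<p$, that is, $v\in F^pH$. Hence \eqref{eqembedding} is an embedding.

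Now apply this to $H^*$, which satisfies the same hypotheses, and dualize. We find that $H$ is a quotient of a sum of twists of $W^{\otimes gm}$. For large $n$, the space $H(-n)$ is thus a quotient of a finite sum of spaces $W^{\otimes gm}(-j)$ with $j\ge0$. Both $W$ and $\Q$ are direct summands of $N$, and $\Q(-1)=\Wedge^2E$ is a direct summand of $N^{\otimes2}$. So $W^{\otimes gm}(-j)$ is a direct summand of $N^{\otimes k}$ for all $k\ge gm+2j$, which completes the proof.
\end{proof}

\begin{rmk}\label{rmkW}
If $H$ is pure of weight $w$, there is a natural choice of $W$. The complexification of $H\otimes\Q(i)$ is $H_\C\oplus H_\C$, and complex conjugation exchanges the two summands. Let $W_p$ be $H\otimes\Q(i)$ with
$$F^1W_p=F^pH\oplus F^{w+1-p}H.$$
This is a weight one structure. Put $W=E\oplus\bigoplus_pW_p$, where $p$ runs over the integers with $0\ne F^pH\ne H_\C$. The field of definition of $F^1W$ contains $i$, because of the summand $E$. Hence all $F^pH$ are defined over it.
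\end{rmk}

\subsection{Quotients of tensor powers and models}

\begin{defn}
Let $V$ be a model graded by a free abelian group $\Theta$ of finite rank, and let $\omega\in\Theta\smallsetminus2\Theta$. We say that $(V,\omega)$ \emph{presents} the filtered space $H$ \emph{in degree} $c$ if
$$(\Wedge V)_0=\Q,\qquad\HH^j(V)_\omega=0\ \text{ for }j<c,\qquad\HH^c(V)_\omega\cong H.$$
\end{defn}

\begin{prop}\label{propmodel}
Let $W$ be a weight one structure and $N=W\oplus\Q$. Let $\phi:N^{\otimes k}\otimes U\to H$ be a quotient map, with $U$ trivially filtered and $k\ge1$. Then there is a graded model presenting $H$ in degree $k+1$.
\end{prop}
\begin{proof}
\emph{The construction.} Let $\Theta$ have basis $\epsilon_1,\dots,\epsilon_k,\eta_1,\dots,\eta_k,\rho,\theta$. We start from the model
$$V_1=\bigoplus_{j=1}^k(W\oplus\Kod\oplus\Kod),$$
with $d=0$ on the copies of $W$. In the $j$-th block, we give $W$ the grade $2\epsilon_j$. We multiply the grades of Example \ref{exKodaira} by $\epsilon_j$ in the first copy of $\Kod$ and by $\eta_j$ in the second. Let $N_j\cong N$ be spanned by $W$ and the form $x$ of the first copy, and let $x_j$ be the form $x$ of the second copy. These are closed forms, of grades $2\epsilon_j$ and $2\eta_j$.

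Next, define \emph{trivially filtered} spaces
$$L_0=H,\qquad L_j=N^{\otimes(k-j)}\otimes U,\qquad M_j=N\otimes L_j\qquad(1\le j\le k).$$
Let $a_j:M_j\to L_{j-1}$ be $\phi$ for $j=1$ and the identity for $j>1$. Let $b_j:M_j\to N_j\otimes L_j$ be the obvious bijection. Put $P=\bigoplus L_j\oplus\bigoplus M_j$ and define $\delta_P:P\to V_1\otimes P$ by
$$\delta_P=0\ \text{ on }L_j,\qquad\delta_P(v)=x_j\otimes a_j(v)-b_j(v)\ \text{ for }v\in M_j.$$
Write $\mu_j=2(\epsilon_1+\dots+\epsilon_j+\eta_{j+1}+\dots+\eta_k)$. We give $L_j$ the grade $\rho-\mu_j$ and $M_j$ the grade $\rho-\mu_j+2\epsilon_j=\rho-\mu_{j-1}+2\eta_j$. Then $\delta_P$ is homogeneous.

To obtain a weight one structure from $P$, we tensor it with $Q=E\oplus E'$. Define $\delta_Q:Q\to E''\otimes Q$ by
$$\delta_Q(y)=x''\otimes x'+y''\otimes y',\qquad\delta_Q(x)=\delta_Q(x')=\delta_Q(y')=0.$$
Here $E$ and $E''$ have grade $\theta$ and $E'$ has grade $0$. Finally put
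$$V=V_1\oplus E''\oplus(P\otimes Q),\qquad d|_{E''}=0,\qquad d(v\otimes q)=\delta_P(v)\otimes q+v\otimes\delta_Q(q),$$
where the last expression is read in $(V_1\oplus E'')\wedge(P\otimes Q)$.

\emph{$V$ is a model.} The forms appearing in $\delta_P$ and $\delta_Q$ are closed, and applying either operator twice gives zero. The two mixed terms in $d^2(v\otimes q)$ cancel because one-forms anticommute. So $d^2=0$. Nilpotence is seen by adjoining to the model $V_1\oplus E''$ the spaces $L_j\otimes E'$, $L_j\otimes E$, $M_j\otimes E'$, $M_j\otimes E$ in this order. Since $\delta_Q(x+iy)=i\,\delta_Q(y)$ has type $(1,1)$, the differential maps $P\otimes F^1Q$ into $F^1\Wedge^2V$.

\emph{The cohomology.} The coefficient of $\rho$ in the grade of a monomial counts its factors from $P\otimes Q$. The grades of the other generators are positive multiples of basis vectors. Hence $(\Wedge V)_0=\Q$, and for $\omega=\rho+\theta$ we have
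$$(\Wedge V)_\omega=C\otimes C',\qquad C=(\Wedge V_1\otimes P)_\rho,\qquad C'=[\,E\to E''\otimes E'\,],$$
with $P$ in degree $0$ and $C'$ in degrees $1$ and $2$. The lowest cohomology of $C'$ is the trivially filtered line $\Q x$ in degree $1$. By Lemma \ref{lemKunneth}, it suffices to show that the cohomology of $C$ is $H$, placed in degree $k$.

The complex $C$ is an extension of $\bigoplus(\Wedge V_1)_{\mu_j-2\epsilon_j}\otimes M_j$ by $\bigoplus(\Wedge V_1)_{\mu_j}\otimes L_j$. By Example \ref{exKodaira}, the inclusions
\begin{align*}
N_1\wedge\dots\wedge N_j\wedge x_{j+1}\wedge\dots\wedge x_k&\ \subset\ (\Wedge V_1)_{\mu_j},\\
N_1\wedge\dots\wedge N_{j-1}\wedge x_{j+1}\wedge\dots\wedge x_k&\ \subset\ (\Wedge V_1)_{\mu_j-2\epsilon_j}
\end{align*}
are filtered homotopy equivalences over $\C$. By the five lemma, applied to each $F^p$, we may replace $C$ by the subcomplex
\begin{equation}\label{eqtelescope}
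\bigoplus_{j=1}^kN^{\otimes(j-1)}\otimes M_j\longrightarrow H\oplus\bigoplus_{j=1}^kN^{\otimes j}\otimes L_j
\end{equation}
in degrees $k-1$ and $k$.

As a vector space, every summand in \eqref{eqtelescope} other than $H$ is $N^{\otimes k}\otimes U$. Up to sign, the $j$-th summand on the left maps by the identity to the $j$-th summand on the right. It also maps to the preceding one, by the identity if $j>1$ and by $\phi$ if $j=1$. So \eqref{eqtelescope} is injective, its cokernel is identified with $H$, and each $N^{\otimes j}\otimes L_j$ maps to the cokernel by $\pm\phi$. Since $F^0N=N_\C$, we have
$$F^p(N^{\otimes j}\otimes L_j)\subseteq F^p(N^{\otimes k}\otimes U),$$
with equality for $j=k$. Likewise $F^pL_0\subseteq F^pH$. The filtration on the cokernel is therefore $\phi(F^p(N^{\otimes k}\otimes U))=F^pH$.
\end{proof}

\begin{rmk}\label{rmkshift}
Suppose that $(V,\omega)$ presents $H$ in degree $c$, and grade $V\oplus\Kod$ by $\Theta\oplus\Z$. By Example \ref{exKodaira} and Lemma \ref{lemKunneth}, this model presents $H$ in degree $c+1$ with the grade $(\omega,2)$, and $H(-2)$ in degree $c+3$ with the grade $(\omega,4)$. So if some twist $H(-n)$ is presented in some degree $c$, we can arrange for $c-2n$ to be any given integer.
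\end{rmk}

\section{Hodge structures coming from complex manifolds}

\subsection{Hodge structures as cohomology groups}

\begin{prop}\label{propisolate}
Suppose that a filtered space $H$ is presented in degree $c\ge1$. Then for every sufficiently large integer $a$ there is a compact complex manifold $X$ with
$$\HH^{c+4a+4}(X,\Q)\cong H(-2a-1).$$
\end{prop}
\begin{proof}
Let $(V,\omega)$ be a presentation and put $\ell=c+2$.

\emph{Step 1: moving $H$ to grade zero.} Choose a homomorphism $\lambda:\Theta\to\Z$ such that $\lambda(\omega)$ is odd and $\lambda$ is injective on the finite set formed by $\omega$ and the grades occurring in $\Wedge V$. This is possible because $\omega\notin2\Theta$. Grade the model $V^+=V\oplus E$, with $d|_E=0$, by $\Z$: the space $V_\nu$ gets the grade $2\lambda(\nu)$ and $E$ gets the grade $-\lambda(\omega)$. Then
$$(\Wedge V^+)_0=\Q\oplus\big((\Wedge V)_\omega\otimes\Wedge^2E\big).$$
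So $\HH^*(V^+)_0=\Q\oplus I$, where $I$ lies in degrees $\ge\ell$ and $I^\ell\cong H(-1)$. Let $\tau$ be the involution of $V^+$ which is $(-1)^{\lambda(\nu)}$ on $V_\nu$ and the identity on $E$. It acts by $-1$ on $I$.

\emph{Step 2: removing the other grades.} Let $\mathbf k$ be a cyclic number field of odd degree $r>\ell$; it is totally real. Let $\UU$ be its group of totally positive units. The group $\Delta=\Gal(\mathbf k/\Q)\times\langle\tau\rangle$ is cyclic of order $2r$. Let $\chi$ be its character of order two.

Put $\mathfrak n=(V^+)^*$ and regard $\mathfrak n\otimes\mathbf k$ as a Lie algebra over $\Q$. Over $\R$ it is a product of copies of $\mathfrak n_\R$, indexed by the embeddings $\iota:\mathbf k\to\R$, and we give it the product complex structure. Let $u\in\UU$ act by $u^j$ on the part dual to grade $j$. Choose a lattice $\Lambda\subset\mathfrak n$ compatible with the grading and with $\tau$. Then $\Lambda\otimes\mathcal O_{\mathbf k}$ defines a complex nilmanifold $X_0$ on which $\UU\rtimes\Delta$ acts holomorphically, and
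$$\HH^*(X_0,\C)=\bigotimes_\iota\HH^*(V^+)_\C.$$
On the component with grades $(j_\iota)$, the group $\UU$ acts by the character $\prod\iota(u)^{j_\iota}$. By Dirichlet's unit theorem this character is trivial only if all $j_\iota$ are equal. If they are equal and nonzero, the component lies in degrees $\ge r$. So in degrees $\le\ell$ the $\UU$-invariants are $(\C\oplus I_\C)^{\otimes r}$. The part on which $\tau=-1$ vanishes in degrees $<\ell$, and in degree $\ell$ it is $\bigoplus_\iota I^\ell_\C$.

Extend an alternating form on $\mathfrak n$ to $\mathfrak n\otimes\mathbf k$ by $\mathbf k$-multilinearity and compose with the trace of $\mathbf k$. This is a rational operation, equal over $\C$ to the sum of the pullbacks from the $r$ factors. It therefore gives an isomorphism of filtered spaces
$$H(-1)\cong I^\ell\cong\HH^\ell(X_0,\Q)^\UU_\chi,$$
where the subscript denotes the $\chi$-eigenspace. Moreover, each class in $F^p$ of the right hand side is represented by a closed $\UU$-invariant form in $F^p$.

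Let $\UU\otimes\Z[i]$ act on $X_0$ through its real part, and form the compact complex manifold
$$X_1=\big((\UU\otimes\C)\times X_0\big)/(\UU\otimes\Z[i]).$$
It is a flat bundle over a complex torus $T$, and $\Delta$ acts on it, preserving the fiber $X_0$ over the origin. Nontrivial rank one local systems on $T$ have no cohomology. So the Leray spectral sequence has $E_2^{p,q}=\HH^p(T)\otimes\HH^q(X_0)^\UU$. As $\tau$ acts trivially on $T$, the part with $\tau=-1$ vanishes for $q<\ell$. Hence restriction
$$\HH^\ell(X_1,\Q)_\chi\longrightarrow\HH^\ell(X_0,\Q)^\UU_\chi$$
is injective. It is surjective on each $F^p$, since $\UU$-invariant forms on $X_0$ define forms of the same type on $X_1$. Thus $\HH^\ell(X_1,\Q)_\chi\cong H(-1)$.

\emph{Step 3: removing the other characters.} Take $a$ with $2a+1>\dim_\R X_1$, put $m=\ell+4a+2$, and take $b$ with $2b+1>m$. Let $Y=S^{2a+1}\times S^{2b+1}$ and $Y'=S^{2b+1}\times S^{2b+1}$ be Calabi--Eckmann manifolds \cite{CE}. By \cite{Bor}, the only Dolbeault cohomology of $Y$ in total degree $2a+1$ has type $(a,a+1)$. So $\HH^{2a+1}(Y,\Q)\cong\Q(-a)$.

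Let $\Delta$ act on $Y\times Y$ through $\chi$ by exchanging the factors. Let it act on $Y'$ by multiplying the first sphere by $2r$-th roots of unity. The latter action is holomorphic, free, and trivial on cohomology. Put
$$X=(X_1\times Y\times Y\times Y')/\Delta.$$
In degrees $\le m$, the cohomology of $Y\times Y\times Y'$ lies in degrees $0$, $2a+1$ and $4a+2$. By the choice of $a$, only the last degree contributes to $\HH^m(X_1\times Y\times Y\times Y')$. In that degree the cohomology is $\Q(-2a)$. The group $\Delta$ acts on it by $\chi$, because its generator is the product of two classes of odd degree which are exchanged. Averaging forms over $\Delta$ shows that $\HH^m(X,\Q)$ is the space of invariants with the induced filtration. We conclude that
\[
\HH^m(X,\Q)\cong\HH^\ell(X_1,\Q)_\chi\otimes\Q(-2a)\cong H(-2a-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
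By Lemma \ref{lemNomizu}, a cohomology group of a complex nilmanifold is a subquotient of an exterior power of a weight one structure. By Lemma \ref{lemstable}, all twists of its direct summands are transversal.

Conversely, let $H$ be transversal. By Remark \ref{rmkW} and Propositions \ref{propquotient} and \ref{propmodel}, some twist $H(-n_0)$ is presented in some degree $c$. By Lemma \ref{lemNomizu} it is a direct summand of the cohomology of a complex nilmanifold. This proves (i).

By Remark \ref{rmkshift} we may assume that $c-2n_0=w-2$. Proposition \ref{propisolate} gives a manifold $X$ with $\HH^m(X,\Q)\cong H(-n)$, where $m=c+4a+4$ and $n=n_0+2a+1$. Then $m=w+2n$, which proves (ii).
\end{proof}

\subsection{Families over Shimura varieties}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $H$ be the representation defining $\mathbb V$, and let $H_h$ be the Hodge structure at $h\in\DD$. Remark \ref{rmkW} gives a representation $W$ of $G$ with weight one structures $W_h$. Their filtrations depend holomorphically and $G(\R)^+$-equivariantly on $h$. Put $N=W\oplus\Q$.

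\emph{An equivariant quotient map.} For a $\Q$-linear map $\psi:N^{\otimes k}\to H$ and an integer $n$, the points $h$ at which $\psi$ is a morphism $N_h^{\otimes k}\to H_h(-n)$ form a closed analytic subset of $\DD$. There are countably many triples $(k,n,\psi)$. Choose $h_0\in\DD$ outside all those subsets which are proper.

By Lemma \ref{lemShimura}, Proposition \ref{propquotient} applies to $H_{h_0}$. Let $k$ and $n$ be the integers it provides. Let $U$ be the space of \emph{all} morphisms of filtered spaces $N_{h_0}^{\otimes k}\to H_{h_0}(-n)$, with the trivial filtration. Then evaluation
$$\phi:N^{\otimes k}\otimes U\longrightarrow H(-n)$$
is a quotient map at $h_0$. By the choice of $h_0$, the space $U$ consists of the rational linear maps which are morphisms at every point of $\DD$. It is therefore stable under $G(\Q)\cap G(\R)^+$, and hence under its Zariski closure $G$. So $\phi$ is $G$-equivariant. Since $G(\R)^+$ acts transitively on $\DD$, the map $\phi$ is a quotient map at every point.

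\emph{A family of nilmanifolds.} Apply Proposition \ref{propmodel} and Remark \ref{rmkshift} to $\phi$. The graded $\Q$-vector space $V$, its differential, and the identification of $\HH^c(V)_\omega$ with $H$ do not involve the filtrations. They are $G$-equivariant, where $G$ acts through $W$, $U$ and $H$ and trivially on the auxiliary copies of $E$. The filtration $F^1V_h$ depends holomorphically and equivariantly on $h$, and at every $h$ we obtain a presentation of the same twist of $H_h$.

As $\Gamma$ is arithmetic, it preserves a lattice in $V^*$ compatible with the grading. Let $M$ be the associated real nilmanifold. On $\DD\times M$ consider the almost complex structure with
$$T^{0,1}=T^{0,1}\DD\oplus(F^1V_h)^\perp,$$
where $(F^1V_h)^\perp\subset V^*_\C$ is viewed as a space of invariant vector fields. These spaces are Lie subalgebras. They have local frames depending holomorphically on $h$, and such frames commute with the vector fields of type $(0,1)$ on $\DD$. So the structure is integrable. The diagonal action of $\Gamma$ is holomorphic, and $\Gamma\backslash(\DD\times M)\to S$ is a proper holomorphic submersion. By Lemma \ref{lemNomizu}, its cohomology in degree $c$ has a twist of $\mathbb V$ as a filtered direct summand.

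\emph{The full cohomology group.} Carry out the proof of Proposition \ref{propisolate} with a lattice $\Lambda$ which is also stable under $\Gamma$. The argument just given makes $\DD\times X_0$ a holomorphic family over $\DD$. The action of $\Gamma$ on it commutes with that of $\UU\rtimes\Delta$. So the products and quotients in Steps 2 and 3 can be formed over $\DD$, equivariantly for $\Gamma$. This gives $f:\Gamma\backslash(\DD\times X)\to S$. The isomorphism of Proposition \ref{propisolate} is independent of $h$ and $\Gamma$-equivariant, and it matches the filtrations at every $h$. Adjusting the degree as in the proof of Theorem \ref{thmA}, we obtain the required isomorphism of variations.
\end{proof}

\subsection{Examples}

\subsubsection{Hodge structures of type $(n,0,\dots,0,n)$}

Here the only nontrivial step of the filtration occurs at two consecutive indices. So transversality says that this step is stable under all derivations, that is, defined over $\Qbar$. For instance, let $H=\Q^2$ have type $\{(3,0),(0,3)\}$ with $F^3$ spanned by $(1,t)$, $t\notin\R$. Then $H$ comes from a complex nilmanifold if and only if $t$ is algebraic. For $t=2^{1/3}e^{2\pi i/3}$ we have $\trdeg H=0$ and $\hcodim H=1$. Thus $H$ violates Kreutz's inequality, and a twist of it is a cohomology group of a compact complex manifold.

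\subsubsection{The exceptional tube domain}

The Hermitian domain of type $E_7$ has dimension $27$. It carries a variation of weight three with Hodge numbers $(1,27,27,1)$, and Gross \cite{Gross} raised the question of its geometric realization. By Theorem \ref{thmB}, on an arithmetic quotient it is, up to a twist, a full cohomology sheaf of a family of compact complex manifolds. It is also a direct summand in a family of complex nilmanifolds, and these have trivial canonical bundle \cite{BDV}.

\subsubsection{Hodge structures of Calabi--Yau type}

We finish by constructing the example of Theorem \ref{thmC}.

\begin{proof}[Proof of Theorem \ref{thmC}]
On $\Q^4$ consider the symplectic form $\psi(u,v)=u_0v_3-u_3v_0+u_1v_2-u_2v_1$. For $c\in\Q$ put
$$\Omega(t)=(1,\ t,\ 3t^2+4ct^3,\ -t^3-2ct^4).$$
One checks that $\psi(\Omega,\Omega')=0$, and hence $\psi(\Omega,\Omega'')=0$. Let $H_t$ be $\Q^4$ with the filtration
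$$F^3=\langle\Omega(t)\rangle,\qquad F^2=\langle\Omega(t),\Omega'(t)\rangle,\qquad F^1=\Omega(t)^\perp,\qquad F^0=\C^4.$$
Since $\Omega$ has rational coefficients, $\partial(\Omega^{(j)}(t))=\partial(t)\,\Omega^{(j+1)}(t)$. So $H_t$ is transversal. For $c=0$ and $t=i$ it is the third symmetric power of a weight one structure of rank two, polarized by $\pm\psi$. The Hodge--Riemann inequalities are open conditions. We can therefore fix a small $c\ne0$ such that $H_t$ is a polarizable Hodge structure of weight three for all $t$ in a disc around $i$. By Theorem \ref{thmA}(ii), it suffices to show that only countably many of these $H_t$ come from algebraic geometry.

By spreading out and the algebraicity of loci of Hodge classes \cite{CDK}, there are countably many polarizable integral variations of type $(1,1,1,1)$, on smooth connected algebraic varieties, whose fibers include all Hodge structures of this type coming from algebraic geometry. Take one of them, with base $B$, and one of the countably many rational trivializations over the universal cover $\widetilde B$. The line $F^3$ defines a holomorphic map $\pi:\widetilde B\to\PP^3$. It has rank at most one by Griffiths transversality. Let $Z\subset\PP^3$ be the rational quartic curve parametrized by $\Omega$. We must show that $\pi(\widetilde B)\cap Z$ is countable.

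Suppose not. Then $\pi$ is nonconstant on some irreducible component of $\pi^{-1}(Z)$. Near a general point of this component $\pi$ has constant rank one, so it maps a whole neighborhood into $Z$. By analytic continuation $\pi(\widetilde B)\subseteq Z$, and hence the monodromy preserves $Z$. The identity component of the Zariski closure of the monodromy is semisimple. It is nontrivial by the theorem of the fixed part, since $\pi$ is nonconstant \cite{DelII, Sch}. As $Z$ spans $\PP^3$, the image of this group in $\mathrm{PGL}_4$ acts faithfully on the normalization $\PP^1$ of $Z$, so it is all of $\mathrm{PGL}_2$. The linear forms on $\PP^3$ then give a four-dimensional $\mathrm{SL}_2$-stable subspace of $\HH^0(\PP^1,\mathcal O(4))$. This is impossible, because that representation is irreducible of dimension five.
\end{proof}

\end{document}
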